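\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\bv}{\mathbf v}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\stmt}[2]{\medskip\noindent{\bf #1:} {\sl #2}\medskip}

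\title{\bf Density Theorems for regular orbital integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $GL(n)$ act on $GL(n+1)$ by conjugation, over an arbitrary local field. We prove that the integrals over regular orbits span a weakly dense subspace of the space of invariant distributions. This was conjectured by Aizenbud, Gourevitch, Rallis and Schiffmann, and it strengthens their theorem that invariant distributions are fixed by transposition. We prove the same result for unitary groups, and for orthogonal groups in characteristic different from 2.
\end{abstract}

\centerline{\bf Introduction}
\bigskip

Let $F$ be a local field; it may be archimedean or of positive characteristic. Let $V$ be an $F$-vector space of dimension $n\ge 0$. Put $W=V\oplus Fe$, and let $e^*$ be the linear form with kernel $V$ and value $1$ at $e$. The group $G=GL(V)$ acts on $M=GL(W)$ by conjugation. We call $m\in M$ \emph{regular} if $e$ is a cyclic vector for $m$ and $e^*$ is a cyclic vector for ${}^tm$. A regular element has a closed orbit and a trivial stabilizer.

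Throughout, $\chi$ is a unitary character of $G$, of finite order if $F$ is archimedean. For a $G$-space $E$ we write $\cS(E)$ for the locally constant compactly supported functions if $F$ is non archimedean, and for the Schwartz functions otherwise. A distribution is a linear form on $\cS(E)$, continuous in the archimedean case. We put $(gf)(x)=f(g^{-1}x)$ and denote by $\cS'(E)^{G,\chi}$ the space of distributions with $T(gf)=\chi(g)T(f)$. For regular $x$ it contains the orbital integral
\[ O_x(f)=\int_G f(gx)\chi(g)\,dg .\]

\stmt{Theorem 1}{The distributions $O_m$, for $m$ regular, span a weakly dense subspace of $\cS'(M)^{G,\chi}$. Equivalently, a function whose regular orbital integrals vanish is killed by every element of $\cS'(M)^{G,\chi}$.}

We deduce this from a linearized statement. Let $\fg$ be the Lie algebra of $G$, and put $\VV=V\oplus V^*$ and $\cX=\fg\times\VV$. Call $(X,v,v^*)$ regular if $v$ is cyclic for $X$ and $v^*$ is cyclic for ${}^tX$.

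\stmt{Theorem 2}{The regular orbital integrals span a weakly dense subspace of $\cS'(\cX)^{G,\chi}$.}

Now let $D$ be a separable quadratic extension of $F$ (the unitary case), or let $D=F$ have characteristic different from $2$ (the orthogonal case). Let $W=V\oplus De$ be an orthogonal sum of non degenerate hermitian spaces over $D$, with $\dim V=n$; the form $\langle\cdot,\cdot\rangle$ is linear in its first variable. Let $M$ and $G$ be the isometry groups of $W$ and $V$. Put $\VV=V$ and $\cX=\fg\times\VV$. An element $m\in M$ is regular if $e$ is cyclic for $m$, and $(X,v)\in\cX$ is regular if $v$ is cyclic for $X$.

\stmt{Theorem $\mathbf 1'$}{Suppose that $\chi$ is the restriction of a character of $M$, unitary, and of finite order if $F$ is archimedean. Then the regular orbital integrals span a weakly dense subspace of $\cS'(M)^{G,\chi}$.}

\stmt{Theorem $\mathbf 2'$}{In the orthogonal and unitary cases, the regular orbital integrals span a weakly dense subspace of $\cS'(\cX)^{G,\chi}$.}

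Complete $e$ to a basis of $W$ by a basis of $V$, orthogonal in the hermitian cases. In this basis let $\sigma(m)={}^tm$ in the linear case and $\sigma(m)=\overline m^{\,-1}$ in the other two. Every regular orbit is stable under $\sigma$, and we obtain the following.

\stmt{Corollary}{Every $G$-invariant distribution on $M$ is fixed by $\sigma$. If $F$ is non archimedean, then $\dim\Hom_G(\pi,\rho)\le1$ for all irreducible admissible representations $\pi$ of $M$ and $\rho$ of $G$.}

The plan of the proof is as follows. Section 1 reduces everything to Theorems 2 and $2'$, which are proved by induction on $n$. Let $K$ be the space of functions on $\cX$ whose regular orbital integrals vanish. In section 2 we show that invariant distributions see $K$ only along a singular set, and that $K$ is stable under partial Fourier transforms. For non archimedean $F$ it follows that a dilation of $\VV$ acts on the image of $K$ in the coinvariants by a scalar whose modulus is not $1$.

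The main step is to prove that all eigenvalues of this dilation on the coinvariants have modulus $1$. This is done in sections 3 and 4. Let $Y$ be the Fourier variable dual to $X$. We follow the vectors $v,Yv,Y^2v,\dots$, one Fourier expansion at a time. At each stage an eigenvector must be concentrated where certain homogeneous invariants vanish. When the sequence stops, the dilation is realized by a central element of a Levi subgroup, and the two modulus factors which appear cancel. Section 5 treats archimedean fields, where a vanishing theorem of McGerty and Nevins takes the place of this analysis. The standard tools, and that theorem, are stated in the Appendix.

We now compare with earlier work. For non archimedean fields of characteristic $0$, the Corollary is the main result of Aizenbud, Gourevitch, Rallis and Schiffmann \cite{AGRS}. Multiplicity one was extended to archimedean fields in \cite{AG1,SZ}, to $GL(n)$ in positive characteristic in \cite{AAG,M2}, and to orthogonal and unitary groups in odd characteristic in \cite{M1}. We have not found the case of unitary groups in characteristic $2$ in the literature. None of these theorems is used in our proof of density.

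Theorem 2, for $\chi=1$ and $p$-adic $F$, is conjectured in the introduction of \cite{AGRS} as the explanation for the symmetry of invariant distributions. It is the analogue of Harish-Chandra's density theorem for the adjoint action \cite{HC}. The linear case with quadratic $\chi$ and the unitary case together form the \emph{density principle} for the Jacquet--Rallis trace formula. To our knowledge this was known only in low rank; see W. Zhang \cite{Z1} for $GL(2)$ acting on $\mathfrak{gl}(3)$. In arbitrary rank, Chaudouard and Zydor \cite{CZ} proved that the particular distributions on the geometric side of the trace formula lie in the weak closure of the regular orbital integrals. The general statement is still described as expected in \cite{MSY}.

Several ingredients are borrowed. The descent of Lemma \ref{descent} goes back to \cite{RS}. Lemma \ref{stable} is the local trace formula argument of \cite{Z2,X}, and the use of the Weil representation follows \cite{AGRS}. The argument of sections 3 and 4 was suggested by the Kirwan--Ness stratifications of \cite{MN} and by Losev's results on quantized Gieseker varieties \cite{L}. We do not treat orthogonal groups in characteristic $2$, nor characters of infinite order or non tempered distributions over archimedean fields.

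\section{Theorem 1($1'$) follows from Theorem 2($2'$)}

Let $E$ be a $G$-space with a given invariant open set of regular points. Write $K(E)$ for the space of $f\in\cS(E)$ with $O_x(f)=0$ for all regular $x$. We say that $(G,E)$ \emph{has density} if every element of $\cS'(E)^{G,\chi}$ vanishes on $K(E)$. By the bipolar theorem this is equivalent to weak density of the span of the $O_x$. Lemma \ref{perm} shows that the property is compatible with localization, Frobenius descent and products.

In the linear case $\mathrm{End}(W)=\cX\times F$, with trivial action on $F$, and the two notions of regularity agree. The group $M$ is the open set where the invariant function $\det$ is non zero. So Theorem 1 follows from Theorem 2 by taking a product and localizing.

We turn to the hermitian cases. Call $(m,w)\in M\times W$ regular if $w$ is cyclic for $m$.

\begin{proposition}\label{group}
Theorem $2'$ implies that $(M,M\times W)$ has density.
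\end{proposition}

\pf We localize with respect to the characteristic polynomial of $m$.

In the unitary case fix $\theta\in D\setminus F$, and let $\xi\in D$ have norm $1$. The map
\[ X\mapsto m=\xi(X-\theta)(X-\overline\theta)^{-1} \]
identifies the self-adjoint $X$ with $\det(X-\overline\theta)\ne0$ and the $m\in M$ with $\det(m-\xi)\neq0$. It is equivariant and $D[m]=D[X]$. Multiplication by a non zero scalar of trace $0$ identifies the self-adjoint operators with the Lie algebra of $M$. Hence Theorem $2'$ gives density where $\det(m-\xi)\ne0$. These open sets cover $M$ as $\xi$ varies.

In the orthogonal case, write the characteristic polynomial of a given element as $P_0=(T+1)^aP_0^+$ with $P_0^+(-1)\ne0$. Each monic $P$ close to $P_0$ factors uniquely as $P^-P^+$, with $P^-$ close to $(T+1)^a$ and $P^+$ close to $P_0^+$. We may assume that $P^\pm(\mp1)\ne0$, and that no root of $P^-$ is a root of $P^+$ or the inverse of one. If $m$ has characteristic polynomial $P$, then $W$ is the orthogonal sum of the spaces $W^\pm=\ker P^\pm(m)$.

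The group $M$ has finitely many orbits on such decompositions, all open. Frobenius descent reduces us to $O(W^+)\times O(W^-)$ acting on an open subset of $\prod_\pm O(W^\pm)\times W^\pm$. The Cayley transforms $X^\pm=(m^\pm\mp1)(m^\pm\pm1)^{-1}$ identify this subset with an open subset of $\prod_\pm\mathfrak{so}(W^\pm)\times W^\pm$ defined by conditions on characteristic polynomials. Since $P^+$ and $P^-$ are coprime, $w$ is cyclic for $m$ if and only if both components $w^\pm$ are cyclic for $X^\pm$. We conclude by Theorem $2'$ and Lemma \ref{perm}. \epf

On a small neighborhood $\Omega$ of $\langle e,e\rangle$ in $F$ there is a continuous function $c$, Nash in the archimedean case, with $c(s)\overline{c(s)}\langle e,e\rangle=s$. By Proposition \ref{group}, the part of $M\times W$ where $\langle w,w\rangle\in\Omega$ has density. By Witt's theorem, $(m,w)\mapsto w/c(\langle w,w\rangle)$ maps it equivariantly onto the orbit $Me=M/G$. The fiber over $e$ is $M\times\Omega$, with trivial action of $G$ on $\Omega$. Thus $(G,M\times\Omega)$ has density, and so does $(G,M)$. This proves Theorem $1'$.

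\medskip\noindent{\bf Remark.} For a separable quadratic extension $D/F$, the unitary Cayley transform above, applied to $X\in\mathfrak{gl}_{n+1}(F)$, gives charts of $\{s\in GL_{n+1}(D):s\overline s=1\}$. So Theorem 2 also gives density for $GL_n(F)$ acting on this symmetric space.

\medskip\noindent{\it Proof of the Corollary.} Take $\chi=1$. A regular $m$ is determined up to $G$-conjugacy by the numbers $e^*(m^ke)$, respectively $\langle m^ke,e\rangle$, for $k\in\ZZ$. Indeed, if $m'$ has the same invariants, then $m^ke\mapsto m'^ke$ defines an element of $G$. These numbers are unchanged by $\sigma$. Moreover $\iota(g)=\sigma(g)^{-1}$ is an involutive automorphism of $G$, so it preserves Haar measure. Hence $O_m(f\circ\sigma)=O_{\sigma(m)}(f)=O_m(f)$. Thus $f-f\circ\sigma\in K(M)$, which gives the first assertion.

Let $F$ be non archimedean. The Gelfand--Kazhdan criterion, in the form of \cite[Corollary 1.1]{AGRS}, holds for all unimodular totally disconnected groups countable at infinity. From the first assertion it gives
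\[ \dim\Hom_G(\pi,\rho^*)\cdot\dim\Hom_G(\pi^*,\rho)\le1 .\]
The character of $\pi$ is $G$-invariant, hence fixed by $\sigma$, so $\pi^*\simeq\pi\circ\iota$. In the same way, using the pair of rank one less, $\rho^*\simeq\rho\circ\iota$. The two dimensions are therefore equal, and both are at most $1$. \epf

\section{Reduction to the singular set}

Theorems 2 and $2'$ are trivial for $n=0$. From now on $n\ge1$, and we assume them in smaller dimension, for all forms and all $\chi$. Put $K=K(\cX)$ and $d=\dim_F\VV$. In the linear case put $D=F$ and write $\bv=(v,v^*)$. In the hermitian cases write $\bv=v$ and $v^*=\langle\cdot,v\rangle$. The functions
\[ \phi_k(X,\bv)=v^*(X^kv) \]
are invariant, and $q=\phi_0$ is a non degenerate quadratic form on the $F$-vector space $\VV$.

\begin{lemma}\label{descent}
For each $k\ge0$, the open set $\{\phi_k\ne0\}$ has density.
\end{lemma}

\pf Let $\Delta_r=\det(\phi_{i+j})_{0\le i,j<r}$. If $\phi_{r-1}$ is the first of the $\phi_i$ which is non zero at some point, then $\Delta_r=\pm\phi_{r-1}^r\neq0$ there. By localization it suffices to treat the sets $\{\Delta_r\neq0\}$ for $r\ge 1$.

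On such a set $V=V^+\oplus V^-$, where $V^+$ is spanned by the $X^iv$ with $i<r$, and $V^-$ is the common kernel of the $v^*\circ X^i$ with $i<r$. In the hermitian cases this sum is orthogonal. There are finitely many orbits of such decompositions, all open. We use Frobenius descent and fix one, with stabilizer $G^+\times G^-$.

Let $X^\pm$ be the diagonal blocks of $X$. Then $(X^+,\bv)$ is a regular element of $\cX(V^+)$. The block $V^+\to V^-$ kills $X^iv$ for $i<r-1$, so it is determined by the component $v^-$ of $X^rv$ in $V^-$, which is arbitrary. The other off-diagonal block is determined by skew-adjointness in the hermitian cases. In the linear case it is determined by the restriction of $v^*\circ X^r$ to $V^-$, again arbitrary. So the fiber is
\[ \cX(V^+)^{\rm reg}\times\cX(V^-). \]
We have $D[X]v=V^+\oplus D[X^-]v^-$, and similarly for $v^*$. Hence a point is regular if and only if its second component is.

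The second factor has density by induction. On the first, the invariants $\phi_0,\dots,\phi_{2r-1}$ determine the matrices of $X^+$ and of $v^*$ (or of the form) in the basis $(X^iv)$. They present $\cX(V^+)^{\rm reg}$ as a principal $G^+$-bundle. Locally it is $G^+\times\Omega$, which has density by Frobenius descent. \epf

This description also shows, by induction, that the Zariski open set of regular elements is non empty. Its complement therefore has measure zero. If $x$ is regular, $g$ can be read off from the cyclic bases attached to $x$ and $gx$. Thus $\|g\|+\|g^{-1}\|\le c(1+\|gx\|)^n$, locally uniformly in $x$. So $O_x(f)$ converges and is continuous on the regular set.

\begin{lemma}\label{stable}
Let $\Phi$ be an endomorphism of $\cS(\cX)$ which commutes with $G$ and has an adjoint $\Phi^*:\cS(\cX)\to\cS(\cX)$ for the $L^2$ product. Then $\Phi K\subset K$.
\end{lemma}

\pf We claim that
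\[ B(f_1,f_2)=\int_G\int_{\cX}f_1(gx)\overline{f_2(x)}\chi(g)\,dx\,dg \]
converges absolutely. Let $A$ be a maximal split torus and $|\cdot|$ the normalized absolute value of $F$. Choose $F$-coordinates $x_i$ on $\cX$ in which $A$ is diagonal, with weights $\alpha_i$. The translates of $f_1$ and $f_2$ by a compact subset of $G$ are bounded by a multiple of $\prod(1+|x_i|)^{-2}$. So for $k,k'$ in a compact set,
\[ \int_{\cX}|f_1(kak'x)f_2(x)|\,dx\le c\prod_i\min(1,|a^{\alpha_i}|^{-1}). \]
In the Cartan decomposition, the density of Haar measure is bounded by a multiple of $\prod\max(1,|a^\alpha|)$, the product being over the weights of $\fg$. This cancels the factors coming from $\fg$. What remains is the integral over $A$ of $\prod\min(1,|a^\alpha|^{-1})$, over the weights of $\VV$. These weights are symmetric and span the rational characters of $A$, so the integral converges.

By Fubini's theorem $B(f_1,f_2)=\int O_x(f_1)\overline{f_2(x)}\,dx$. Hence $f\in K$ if and only if $B(f,\cdot)=0$. Finally $B(\Phi f_1,f_2)=B(f_1,\Phi^*f_2)$. \epf

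Fix a non trivial additive character $\psi$ of $F$. Let $\cF$ be the unitary partial Fourier transform on $\VV$ defined by $\psi$ and the polar form of $q$. By the Lemma, $K$ is stable under $\cF^{\pm1}$.

\begin{proposition}\label{homog}
Let $F$ be non archimedean, and let $\overline K$ be the image of $K$ in the coinvariants $(\cS(\cX)\otimes\chi^{-1})_G$. For $t\in F^\times$, the operator
\[ (\tau f)(X,\bv)=f(X,t^{-1}\bv) \]
acts on $\overline K$ by a scalar of modulus $|t|^{d/2}$.
\end{proposition}

\pf Let $n(b)$ be multiplication by $\psi(bq)$. If $f\in K$, then $n(b)f-f$ belongs to $K(\{q\neq0\})$. By Lemma \ref{descent} it vanishes in the coinvariants. So $n(b)$ and $\cF n(b)\cF^{-1}$ act trivially on $\overline K$.

By Weil's formula \cite{W}, valid in every characteristic, $\cF n(-1/s)\cF^{-1}$ is convolution on $\VV$ with $\gamma(s)|s|^{d/2}\psi(sq)$, where $|\gamma(s)|=1$. Composing on both sides with $n(-s)$ gives the operator
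\[ f\mapsto\gamma(s)|s|^{d/2}(\cF f)(X,-s\bv), \]
which is therefore the identity on $\overline K$. Compare $s=-1$ with $s=-1/t$. \epf

\section{Conclusion of the proof for $GL(n)$}

In this section and the next, $F$ is non archimedean. Fix $t\in F^\times$ with $|t|\ne1$ and $z\in\CC^\times$ with $|z|\neq1$. We must show that $\overline K=0$. By Proposition \ref{homog} it is enough to prove the following.

\begin{proposition}\label{main}
In all three cases, $\tau-z$ is injective on $(\cS(\cX)\otimes\chi^{-1})_G$.
\end{proposition}

We begin with two lemmas common to all cases. Let $\bG=G\times\ZZ$, where $(g,k)$ acts on $\fg$ by $\mathrm{Ad}(g)$ and on $\VV$ by $t^kg$. We identify $\tau$ with $(1,1)$. For a smooth representation $\pi$ of $\bG$, put $H_i(\pi)=H_i(G,\pi\otimes\chi^{-1})$.

Call $\pi$ \emph{good} if $\tau-z$ is injective on $H_0(\pi)$, and \emph{negligible} if $\tau-z$ is bijective on every $H_i(\pi)$. A smooth representation of a closed subgroup of $\bG$ is called good or negligible if its compact induction to $\bG$ is. Induction is never normalized.

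\begin{lemma}\label{formal}
Let $\bH\subset\bG$ be a closed subgroup.

{\rm (i)} Let $0\to\omega'\to\omega\to\omega''\to0$ be an exact sequence of smooth representations of $\bH$, with $\omega''$ negligible. If $\omega'$ is good, or negligible, then so is $\omega$.

{\rm (ii)} Let $\omega$ be an $\bH$-equivariant sheaf on a space $E$. Let $\phi:E\to D$ be continuous and \emph{homogeneous}, meaning that $\phi((g,k)x)=t^{2k}\phi(x)$ for $(g,k)\in\bH$. If $\omega|_{\phi=0}$ is good, then so is $\omega$.
\end{lemma}

\pf (i) Induction is exact, so we may take $\bH=\bG$. The negligible case follows from the five lemma. For the other case, let $x\in H_0(\omega)$ be killed by $\tau-z$. It comes from some $x'\in H_0(\omega')$, and $(\tau-z)x'=\partial y$ with $y\in H_1(\omega'')$. Write $y=(\tau-z)y'$. Then $x'-\partial y'$ is killed by $\tau-z$, so it is zero, and $x=0$.

(ii) The function $\phi$ extends to a $G$-invariant function on $\bG\times_{\bH}E$ which $\tau$ multiplies by $t^2$. So $H_0(\ind\omega)$ is a sheaf on $D$, with stalk $H_0(\ind\omega|_{\phi=0})$ at $0$. The support of an eigenvector of $\tau$ is compact and stable under multiplication by $t^{\pm2}$. It is therefore contained in $\{0\}$, and the eigenvector is determined by its image in the stalk at $0$. \epf

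Let $U\subset V$ be a subspace, totally isotropic in the hermitian cases, and let $P$ be its stabilizer in $G$. We define a cocharacter $\lambda_U$. In the linear case $\lambda_U(s)$ is $s$ on $U$ and $s^{-1}$ on a complement. In the hermitian cases choose a totally isotropic $U'$ dual to $U$; then $\lambda_U(s)$ is $s$, $1$, $s^{-1}$ on $U$, $(U+U')^\perp$, $U'$. Let $P=LN$ be the corresponding Levi decomposition, with Lie algebras $\mathfrak l$ and $\fn$. Put
\[ \delta_P=|\det\mathrm{Ad}|_{\fn}|,\qquad a=\lambda_U(t^{-1}),\qquad\zeta=(a,1)\in\bG. \]

\begin{lemma}\label{levi}
Let $\bH\subset P\times\ZZ$ be a closed subgroup containing $N$ and $\zeta$, and let $\omega$ be a smooth representation of $\bH$. If $\zeta$ acts on $\omega_N$ by the scalar $\delta_P(a)$, then $\omega$ is negligible.
\end{lemma}

\pf Let $\omega'=\ind_{\bH}^{P\times\ZZ}\omega$. Then $\omega'_N=\ind_{\bH/N}^{L\times\ZZ}\omega_N$, and the central element $\zeta$ acts on it by $\delta_P(a)$. By (\ref{shapiro}),
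\[ H_i(\ind_{\bH}^{\bG}\omega)=H_i(L,\omega'_N\otimes\delta_P^{-1}\chi^{-1}). \]
The central element $a$ of $L$ acts trivially on this homology. So $\tau=\zeta a^{-1}$ acts by $\chi(a)^{-1}$, which has modulus $1$. \epf

For the rest of this section $G=GL(V)$. Choose a basis $e_1,\dots,e_n$, and let $U_j$ be the span of $e_1,\dots,e_j$. Write $U^\perp\subset V^*$ for the annihilator of $U$, and $u\otimes b$ for the endomorphism $x\mapsto b(x)u$. For $0\le j\le n$ define
\begin{gather*}
\bH_j=\{(g,k):t^kge_i\in e_i+U_{i-1}\text{ for }1\le i\le j\},\qquad
\fa_j=\sum_{i\le j}e_i\otimes U_i^\perp,\\
Z_j=\{(X,v^*)\in\fg\times V^*:v^*(F[X]U_j)=0\}.
\end{gather*}
The group $\bH_j$ preserves $\fa_j$ and $Z_j$. Since $\fa_jV\subset U_j$, translating $X$ by an element of $\fa_j$ does not change $F[X]U_j$. So the additive group $\fa_j$ acts on $Z_j$.

Let $j\ge1$ and $y\in V/U_j$. Choose $Y\in\fg$ with
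\begin{equation}\label{Y}
Ye_i\in e_{i+1}+U_i\quad(1\le i<j),\qquad Ye_j\equiv y\bmod U_j,
\end{equation}
and define a character of $\fa_j$ by $\psi^j_y(B)=\psi(\tr YB)$. Let $\psi^0_y$ be trivial. Since $\tr(Y(e_i\otimes b))=b(Ye_i)$, the character does not depend on the choice of $Y$. Moreover $y\mapsto\psi_y^j$ is a bijection onto the characters of $\fa_j$ which extend $\psi^{j-1}_{e_j}$. If $(g,k)\in\bH_j$, then $gYg^{-1}$ satisfies (\ref{Y}) with $t^kgy$ in place of $y$.

Define representations of the groups $\bH_j$ by
\begin{equation}\label{omega}
\omega_0=\cS(\cX),\qquad\omega_j=\cS(Z_j)_{\fa_{j-1},\psi^{j-1}_{e_j}}\quad(j\ge1),
\end{equation}
where the subscript denotes twisted coinvariants. For $j\ge1$ the action of $\fa_j$ makes $\omega_j$ an $\bH_j$-equivariant sheaf on $V/U_j$. For $j=0$ the same holds, using the coordinate $y=v$. In both cases the stalks are
\[ \omega_{j,y}=\cS(Z_j)_{\fa_j,\psi^j_y}. \]

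\begin{lemma}\label{end}
The stalk $\omega_{j,0}$ is negligible.
\end{lemma}

\pf Stratify $Z_j$ by the dimension of $U=F[X]U_j$. The strata are locally closed and stable under $\fa_j$ and $\bH_j$. On each stratum $U$ depends continuously on $X$, is unchanged by $\fa_j$, and runs through a single $\bH_j$-orbit. Twisted coinvariants are exact. So $\omega_{j,0}$ has a finite filtration whose quotients are induced from the representations
\[ \omega=\cS(Z')_{\fa_j,\psi^j_0}\quad\text{of}\quad\bH=\bH_j\cap(P\times\ZZ). \]
Here $U\supset U_j$ is fixed, $P=LN$ is its stabilizer, and $Z'$ is the part of $Z_j$ where $F[X]U_j=U$. The group $\bH$ contains $N$ and $\zeta$. By Lemmas \ref{formal}(i) and \ref{levi}, it suffices to compute the action of $\zeta$ on $\omega_N$.

We have $Z'=Z''\times\fn$ with $Z''\subset\mathfrak l\times U^\perp$, and $\zeta$ and $N$ act trivially on the base $Z''$. Put $\fb=U_j\otimes U^\perp\subset\fa_j\cap\fn$. The character $\psi_0^j$ is trivial on $\fb$, because $YU_j\subset U_j$ when $y=0$. Hence $\omega_N$ is a quotient of $\cS(Z')_{N\ltimes\fb}$.

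The element $1+A$ of $N$ sends $X$ to $X+[A,X]$. The formula
\[ [X,u\otimes b]=Xu\otimes b-u\otimes(b\circ X) \]
shows, by induction on $i$, that $X^iU_j\otimes U^\perp\subset\fb+[X,\fn]$. Since $U_j$ generates $U$, we get $\fn=\fb+[X,\fn]$. So $N\ltimes\fb$ is transitive on each fiber of $Z'\to Z''$, and it preserves the Haar measure of $\fn$. Integration along $\fn$ therefore gives $\cS(Z')_{N\ltimes\fb}\simeq\cS(Z'')$. On this space $\zeta$ acts by its Jacobian on $\fn$, which is $\delta_P(a)$. \epf

\noindent{\it Proof of Proposition \ref{main} in the linear case.} We show by descending induction that $\omega_j$ is good; the case $j=0$ is the Proposition. By Lemmas \ref{end} and \ref{formal}(i), it suffices to treat the restriction of $\omega_j$ to $y\ne0$. For $j=n$ this is zero. For $j<n$, the group $\bH_j$ is transitive on the non zero vectors of $V/U_j$, and the stabilizer of $e_{j+1}$ is $\bH_{j+1}$. So we must show that the representation
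\[ \omega_{j,e_{j+1}}=\cS(Z_j)_{\fa_j,\psi^j_{e_{j+1}}} \]
of $\bH_{j+1}$ is good.

Consider the functions $v^*(X^ie_{j+1})$ on $Z_j$, for $0\le i<n$. If $B\in\fa_j$, then $(X+B)^ie_{j+1}\equiv X^ie_{j+1}$ modulo $F[X]U_j$, so these functions are $\fa_j$-invariant. If $(g,k)\in\bH_{j+1}$, then $g^{-1}e_{j+1}\in t^ke_{j+1}+U_j$, so they are homogeneous. Each of them makes our representation a sheaf on $F$, and their common zero set is $Z_{j+1}$. Applying Lemma \ref{formal}(ii) to each in turn reduces us to $\omega_{j+1}$, which is good by induction. \epf

\section{Conclusion of the proof in the orthogonal and unitary cases}

We keep $t$, $z$, $\bG$ and Lemmas \ref{formal} and \ref{levi}. Now $U^\perp$ denotes the orthogonal in $V$. For $u,b\in V$ define $u\wedge b\in\fg$ by
\[ (u\wedge b)x=\langle x,b\rangle u-\langle x,u\rangle b. \]
For $X,Y\in\fg$ one has
\begin{equation}\label{wedge}
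[X,u\wedge b]=Xu\wedge b+u\wedge Xb,\qquad
\tr(Y(u\wedge b))=\langle Yu,b\rangle+\overline{\langle Yu,b\rangle}.
\end{equation}
In particular the $F$-valued form $\tr(XY)$ on $\fg$ is non degenerate. For subspaces $U_1,U_2$ we write $U_1\wedge U_2$ for the additive span of the $u\wedge b$ with $u\in U_1$ and $b\in U_2$.

Let $e_1,\dots,e_r$ be a basis of a maximal totally isotropic subspace, and let $U_j$ be the span of $e_1,\dots,e_j$. For $0\le j\le r$ define $\bH_j$ by the same formula as before, and put
\[ \fa_j=\sum_{i\le j}De_i\wedge U_i^\perp,\qquad
Z_j=\{X\in\fg:D[X]U_j\text{ is totally isotropic}\}. \]
We have $\fa_jU_j^\perp\subset U_j$. For $X\in Z_j$ and $B\in\fa_j$ it follows by induction on $p$ that
\begin{equation}\label{triang}
(X+B)^pe_i\in X^pe_i+\sum_{p'<p}X^{p'}U_j\qquad(i\le j).
\end{equation}
Hence translation by $\fa_j$ preserves $Z_j$ and the subspace $D[X]U_j$.

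Put $E_0=V$. For $j\ge1$ let $E_j$ be the affine subspace of those $y\in V/U_j$ for which (\ref{Y}) has a solution $Y\in\fg$. Skew-adjointness gives $E_j\subset U_{j-1}^\perp/U_j$. Also $E_j\supset U_j^\perp/U_j$: if $\langle e_i,f_l\rangle=\delta_{il}$, take $Y=\sum_{i<j}e_{i+1}\wedge f_i+y\wedge f_j$.

By (\ref{wedge}), the restriction of $B\mapsto\psi(\tr YB)$ to $\fa_j$ determines, and is determined by, the classes of the $Ye_i$ modulo $U_i$ for $i\le j$. So we obtain characters $\psi_y^j$, for $y\in E_j$, and these are exactly the extensions of $\psi^{j-1}_{e_j}$. Define $\omega_j$ by (\ref{omega}). As before it is an $\bH_j$-equivariant sheaf on $E_j$, with $(g,k)$ acting by $y\mapsto t^kgy$, and its stalks are $\omega_{j,y}=\cS(Z_j)_{\fa_j,\psi^j_y}$.

\begin{lemma}\label{end2}
The stalk $\omega_{j,0}$ is negligible.
\end{lemma}

\pf Stratify by the dimension of $U=D[X]U_j$. By Witt's theorem, $\bH_j$ is transitive on the totally isotropic subspaces of given dimension containing $U_j$. As in Lemma \ref{end}, we are reduced to the representation $\omega=\cS(Z')_{\fa_j,\psi_0^j}$ of $\bH_j\cap(P\times\ZZ)$, for a fixed $U$. Here $Z'=Z''\times\fn$ with $Z''\subset\mathfrak l$, and $\fn=U\wedge U^\perp$.

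Put $\fb=U_j\wedge U^\perp\subset\fa_j\cap\fn$. This space is stable under $N$, and $\psi_0^j$ is trivial on it by (\ref{wedge}). The proof of Lemma \ref{end} applies once we know that $N\ltimes\fb$ is transitive on $X+\fn$ for each $X\in Z'$.

Let $\fn_2=U\wedge U$. Since $U_j$ generates $U$ under $X$, the first formula of (\ref{wedge}) gives
\[ \fn=\fb+[X,\fn],\qquad\fn_2=(\fb\cap\fn_2)+[X,\fn_2]. \]
Choose $c\in D$ with $c+\overline c=1$. If $A\in\fn$ has weight $1$ for $\lambda_U$, then $1+A+cA^2$ belongs to $N$ and sends $X$ to $X+[A,X]$ modulo $\fn_2$. So the first equality gives transitivity modulo $\fn_2$. If $A\in\fn_2$, then $1+A$ belongs to $N$ and sends $X$ to exactly $X+[A,X]$. So the second equality, which holds at every point of $Z'$, gives transitivity on each coset of $\fn_2$. \epf

\noindent{\it Proof of Proposition \ref{main} in the hermitian cases.} We show by descending induction that $\omega_j$ is good. For $j\ge1$ the function $\langle y,e_j\rangle$ is homogeneous on $E_j$, and its zero set is $U_j^\perp/U_j$. On the latter space, for any $j$, the function $\langle y,y\rangle$ is homogeneous. By Lemma \ref{formal}(ii) we may restrict $\omega_j$ to the isotropic vectors of $U_j^\perp/U_j$. By Lemmas \ref{end2} and \ref{formal}(i) we may then remove $y=0$.

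If $j=r$ nothing is left. If $j<r$, Witt's theorem shows that what is left is the $\bH_j$-orbit of $e_{j+1}$, with stabilizer $\bH_{j+1}$. It remains to prove that $\omega_{j,e_{j+1}}$ is good.

First consider the functions
\[ \langle X^pe_i,e_{j+1}\rangle\qquad(0\le p<n,\ 1\le i\le j) \]
on $Z_j$, in the lexicographic order of $(p,i)$. By (\ref{triang}), each is $\fa_j$-invariant on the zero set of the preceding ones. It is also homogeneous there under $\bH_{j+1}$, because $g^{-1}e_i\in t^ke_i+U_{i-1}$ for $i\le j+1$, and $\langle X^pU_j,U_j\rangle=0$. By Lemma \ref{formal}(ii) we may replace $Z_j$ by their common zero set.

On this set $D[X]U_j$ is orthogonal to $D[X]U_{j+1}$. In particular $D[X]U_{j+1}\subset U_j^\perp$. For $B\in\fa_j$ it follows that $(X+B)^pe_{j+1}\equiv X^pe_{j+1}$ modulo $D[X]U_j$. So the functions $\langle X^pe_{j+1},e_{j+1}\rangle$, for $0\le p<n$, are now $\fa_j$-invariant and homogeneous. Their common zero set is $Z_{j+1}$. Applying Lemma \ref{formal}(ii) again, we reach $\omega_{j+1}$, which is good. \epf

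This proves Theorems 2 and $2'$ for non archimedean fields.

\section{Conclusion of the proof over archimedean fields}

Let $F$ be $\mathbb R$ or $\CC$, and let $\cL$ be the quotient of $\cS'(\cX)^{G,\chi}$ by the subspace of distributions which vanish on $K$. We have to prove that $\cL=0$.

Let $\cX_\CC=\cX\otimes_F\CC$ and let $G_\CC$ be the complexified group, so that $G_\CC=G$ if $F=\CC$. The group $G$ is Zariski dense in $G_\CC$. In the unitary case $(G_\CC,\cX_\CC)$ is the same as in the linear case. The Weyl algebra $\cW$ of $\cX_\CC$ acts on $\cS(\cX)$ and on distributions, by holomorphic operators if $F=\CC$. We give it the Bernstein filtration. Symbols are polynomials on $T^*\cX_\CC$, whose points we write $(X,Y,\bv,\mathbf w)$, using the trace form and $q$ to identify the dual spaces.

By Lemma \ref{stable}, $\cW^G$ acts on $\cL$. So do $\cF$, the partial Fourier transform on $\fg$, and multiplication by $\psi(c\tr X^2)$ for $c\in F$. These last operators are invertible on $\cL$ and normalize $\cW^G$. Since $\chi$ has finite order, the vector fields coming from $\fg$ kill $\cS'(\cX)^{G,\chi}$.

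\begin{lemma}\label{nilp}
Each $\phi_k$ acts locally nilpotently on $\cL$.
\end{lemma}

\pf Let $T\in\cS'(\cX)^{G,\chi}$ be bounded by a Schwartz seminorm involving derivatives of order less than $p$. Let $\eta\in C_c^\infty(\CC)$ be equal to $1$ near $0$. For $f\in K$, the function $(1-\eta(\phi_k/\varepsilon))\phi_k^pf$ belongs to $K(\{\phi_k\ne0\})$, so $T$ kills it by Lemma \ref{descent}. The seminorm of $\eta(\phi_k/\varepsilon)\phi_k^pf$ is $O(\varepsilon)$. Letting $\varepsilon\to0$ gives $T(\phi_k^pf)=0$. \epf

Let $\Gamma$ be the image of $G_\CC^\circ\times\CC^\times$ in $GL(\cX_\CC)$, where $\CC^\times$ acts by dilations of $\VV$. The formula $\vartheta(g,s)=s^2$ defines a character of $\Gamma$. Let $\Lambda\subset T^*\cX_\CC$ be the common zero set of the moment map of $G_\CC$ and of the symbols of all elements of $\cW^G$ which are locally nilpotent on $\cL$.

\begin{lemma}\label{unst}
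Every point of $\Lambda$ is unstable for both $\vartheta$ and $\vartheta^{-1}$.
\end{lemma}

\pf The set $\Lambda$ is stable under the linear symplectic maps induced by the invertible operators listed above. So Lemma \ref{nilp} shows that $v^*((Y+cX)^kv)=0$ on $\Lambda$ for all $k$ and infinitely many $c$, hence for all $c$.

We claim that $v^*(Rv)=0$ for every word $R$ in $X$ and $Y$, and we use induction on the length. The moment map equation has the form $[X,Y]=v\otimes b+u\otimes v^*$, for some vector $u$ and linear form $b$. Hence
\[ v^*(R_1[X,Y]R_2v)=v^*(R_1v)\,b(R_2v)+v^*(R_1u)\,v^*(R_2v), \]
which vanishes by the inductive hypothesis. So for words of the length $k$ under consideration, $v^*(Rv)$ depends only on the number of letters $X$ in $R$. The claim follows by expanding $v^*((Y+cX)^kv)=0$ in powers of $c$.

Let $U$ be the span of the vectors $Rv$. It is stable under $X$ and $Y$ and is killed by $v^*$. In the orthogonal case it is totally isotropic. Consider the one parameter subgroup $s\mapsto(\lambda_U(s),s^{-1})$, with $\lambda_U$ as in section 3. It fixes $\bv$, and it acts with non negative weights on $X$, $Y$ and $\mathbf w$. So our point has a limit as $s\to0$, while $\vartheta$ takes the value $s^{-2}$. By the Hilbert--Mumford criterion the point is unstable for one of $\vartheta^{\pm1}$, the same one for all points of $\Lambda$. The transform $\cF$ exchanges $\bv$ and $\mathbf w$ up to scalars and inverts the dilations, which gives the other. \epf

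Suppose that $\cL\neq0$. Let $h$ be the Euler operator of $\VV$ plus $d/2$. The operators $x_+=q$, $h$ and a suitable multiple $x_-$ of $\cF q\cF^{-1}$ form an $\mathfrak{sl}_2$-triple in $\cW^G$. Both $x_+$ and $x_-$ are locally nilpotent on $\cL$. If $x_+\ell=0$ and $x_-^p\ell=0$, then
\[ 0=x_+^px_-^p\ell=p!\,h(h-1)\cdots(h-p+1)\ell. \]
So there is a non zero $\ell\in\cL$ with $h\ell=\mu\ell$ and $\mu$ real.

Let $I\subset\cW^G$ be the annihilator of $\ell$, and put
\[ \mathcal M=\cW/(\cW\fg+\cW I). \]
This module is not zero. Otherwise, averaging over $G_\CC$ would give $1\in(\cW\fg)^G+I$, and both terms kill $\ell$. The ideal $I$ contains $h-\mu$ and is stable under $\mathrm{ad}\,h$. So, in the notation of Theorem \ref{MN}, $\mathcal M$ is a $\Gamma$-equivariant quotient of $\mathcal M_c$, where
\[ c(\lambda,k)=k\mu\qquad\text{for }(\lambda,k)\in\mathrm{Lie}\,\Gamma=\fg_\CC\oplus\CC. \]
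Every element of $\cW^G$ which is locally nilpotent on $\cL$ has a power in $I$. Hence the singular support of $\mathcal M$ is contained in $\Lambda$.

Let $\beta=(\lambda,k)$ be the differential of a Kirwan--Ness subgroup for one of the characters $\vartheta^{\pm1}$. Then $k\neq0$, and its sign depends only on the character. Choose the character for which $k\mu\le0$. In the shift $s(\beta)$ of Theorem \ref{MN}, the weights of the summand $\fg_\CC$ of $\cX_\CC$ cancel those of $\mathrm{Lie}\,\Gamma$. The weights $\alpha$ of $G_\CC^\circ$ on $\VV_\CC$ add up to zero, so
\[ s(\beta)=\frac12\sum_\alpha|\alpha(\lambda)+k|\ \ge\ \frac{d|k|}2\ >\ 0\ \ge\ c(\beta). \]
By Lemma \ref{unst} and Theorem \ref{MN}, $\mathcal M=0$. This contradiction proves that $\cL=0$, and completes the proof of Theorems 2 and $2'$. \epf

\section{Appendix}

In the non archimedean case, spaces are Hausdorff, locally compact, totally disconnected and countable at infinity, and maps are continuous. In the archimedean case spaces and maps are Nash and open sets are semi-algebraic; see \cite{AG2} for Schwartz functions and Frobenius descent in this setting. Subgroups carry the restriction of $\chi$, and subsets carry the induced notion of regularity.

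\begin{lemma}\label{perm}
{\rm (i) (Localization)} Let $p:E\to E'$ be a $G$-invariant map. If $E$ has density, so does $p^{-1}(\Omega)$ for every open $\Omega\subset E'$. If $E'$ is covered by open sets $\Omega$ such that $p^{-1}(\Omega)$ has density, then $E$ has density.

{\rm (ii) (Frobenius descent)} Let $E=G\times_HE'$, where $G$ and its closed subgroup $H$ are unimodular. Then $(G,E)$ has density if and only if $(H,E')$ has density.

{\rm (iii) (Products)} If $(G_1,E_1)$ and $(G_2,E_2)$ have density, so does their product. Conversely, if $G_2=1$ and $E_2$ is non empty with all points regular, density for the product implies density for $E_1$.
\end{lemma}

\pf (i) For $\varphi\in C_c^\infty(\Omega)$, multiplication by $\varphi\circ p$ maps $\cS(E)$ into $\cS(p^{-1}(\Omega))$. It commutes with $G$ and preserves the vanishing of orbital integrals. Every $f\in\cS(p^{-1}(\Omega))$ is a limit of functions $(\varphi\circ p)f$, and is equal to one of them in the non archimedean case. This gives the first assertion. The second follows by taking $\Omega=E'$ and using a partition of unity on the support of $\varphi$.

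(ii) Integration along $H$ maps $\cS(G\times E')$ onto $\cS(E)$. Let $f$ be the image of $\widetilde f$, and put $f'(x)=\int_G\widetilde f(g,x)\chi(g)\,dg$; every element of $\cS(E')$ arises in this way. Frobenius descent is the bijection $T\mapsto T'$ from $\cS'(E)^{G,\chi}$ onto $\cS'(E')^{H,\chi}$ given by $T(f)=T'(f')$. It sends $O_x$ to $O_x$ for $x\in E'$.

(iii) Let $Q_i$ be the quotient of $\cS(E_i)$ by the common kernel of the equivariant distributions. Equivariant distributions on the product factor through $Q_1\otimes Q_2$, completed in the archimedean case, where the $Q_i$ are nuclear Fr\'echet spaces. The orbital integrals separate the points of each $Q_i$, so their tensor products separate the points of $Q_1\otimes Q_2$. For the converse, use functions $f\otimes\varphi$ and distributions $T\otimes\delta_x$. \epf

Sections 3 and 4 use the following facts from \cite{BZ}. We identify a sheaf on $E$ with its space of compactly supported sections, a non degenerate $\cS(E)$-module. A section is zero if all its stalks are zero. An open subset and its complement give a short exact sequence. An equivariant sheaf on a homogeneous space is compactly induced from a stalk. Coinvariants under a group acting trivially on $E$ form a sheaf whose stalks are the coinvariants of the stalks. Finally, a smooth representation of a finite dimensional $F$-vector space is a sheaf on the dual space; its stalks are the twisted coinvariants, and these are exact functors.

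The functors $H_i(G,\cdot)$ are the left derived functors of coinvariants on smooth representations. A central element of the group acts trivially on them. For a parabolic subgroup $P=LN$, Shapiro's lemma and the exactness of $N$-coinvariants give a functorial isomorphism
\begin{equation}\label{shapiro}
H_i(G,\ind_P^G\omega)\simeq H_i(L,\omega_N\otimes\delta_P^{-1}).
\end{equation}
See \cite[Chapter X]{BW} for the dual statements in cohomology.

The last result is a special case of \cite[Theorems 1.1 and 1.2]{MN}. Let $R$ be a faithful representation of a connected complex reductive group $\Gamma$, with Weyl algebra $\cW$. Let $\vartheta$ be a character of $\Gamma$ and $c$ a character of its Lie algebra. Let $\mu^{\rm can}:\mathrm{Lie}\,\Gamma\to\cW$ be the infinitesimal action on functions, written in symmetrized form, and put
\[ \mathcal M_c=\cW/\cW\,(\mu^{\rm can}+c)(\mathrm{Lie}\,\Gamma). \]
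The Kirwan--Ness subgroups are the optimal destabilizing one parameter subgroups $\beta$ of the $\vartheta$-unstable points of $T^*R$. In particular the numbers $\langle\vartheta,\beta\rangle$ are non zero and all of the same sign. Put
\[ s(\beta)=\frac12\sum_{\alpha\text{ weight of }R}|\alpha(\beta)|-\frac12\sum_{\alpha\text{ root of }\Gamma}|\alpha(\beta)|, \]
where weights are counted with multiplicity.

\begin{theorem}[McGerty--Nevins]\label{MN}
Suppose that $c(\beta)\notin s(\beta)+\ZZ_{\ge0}$ for every Kirwan--Ness subgroup $\beta$. Let $\mathcal M$ be a $\Gamma$-equivariant quotient of $\mathcal M_c$ whose singular support, for the Bernstein filtration, consists of $\vartheta$-unstable points. Then $\mathcal M=0$.
\end{theorem}

\end{document}
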